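# A Langlands classification and a Schur–Weyl equivalence for quantum affine symmetric pairs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Bbbk=\overline{\mathbb C(q)}$ and $U=U_q(L\mathfrak g)$, with $\mathfrak g$ simple. Let $B\subset U$ be the right coideal subalgebra of a quantum affine symmetric pair, with arbitrary Satake diagram and parameters. Let $\mathcal C$ be the category of finite-dimensional type 1 $U$-modules. Let $\mathcal M$ be the category of finite-dimensional weight $B$-modules of [AV2]. It is a module category over $\mathcal C$, and it contains every finite-dimensional simple $B$-module up to twisting by an automorphism.

### Previous results

Simple $B$-modules have been classified in special types, notably for the $q$-Onsager algebra [IT] and in type AII [GM]. In quasi-split type AIII there are geometric families of simple modules [SW], [LSX]. In arbitrary type, the one-dimensional modules were classified recently [Sc].

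Appel and Vlaar proved that a simple $U$-module is generically simple over $B$ [AV1]; see [ALPV] for an analogue for the Drinfeld coproduct. They also constructed formal tensor K-matrices on $M\otimes V$ [AV2]. For a general simple $M$, they left open both generic irreducibility of $M\otimes V$ and rationality of this K-matrix.

Appel and Przeździecki [AP] constructed a functor from modules over orientifold KLR algebras to $\mathcal M$. They expected it to lead to an equivalence with a boundary Hernandez–Leclerc category. The equivalence without boundary is due to Fujita and Naoi [Fu], [Na].

### New results

Write $V_a$ for a spectral shift and $DV$ for the dual. K-matrices relate $M\otimes V$ to $M\otimes\theta V$, where $\theta$ is an involution of $\mathcal C$ determined by $B$. Each fundamental module $L$ has an *exponent* $e(L)\in\mathbb Q$, a normalized valuation of its spectral parameter, with
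$$e(\theta L)=-e(L),\qquad e(DL)=e(L)+1.$$
The simple module whose Drinfeld polynomials are the products of those of fundamental modules $L_1,\dots,L_n$ is denoted $V(L_1,\dots,L_n)$. Details are in §2.

**Theorem A (irreducibility).** Let $M\in\mathcal M$ be simple and let $L_1,\dots,L_n$ be fundamental.

1. $M\otimes L_1\otimes\cdots\otimes L_n$ is simple if and only if all the modules $M\otimes L_i$, $L_i\otimes L_j$ and $L_i\otimes\theta L_j$ ($i\ne j$) are simple.
2. If all $M\otimes L_i$ and $L_i\otimes\theta L_j$ ($i\neq j$) are simple, then $M\otimes V(L_1,\dots,L_n)$ is simple.
3. For every simple $V\in\mathcal C$, the module $M\otimes V_a$ is simple for all but finitely many $a$. The tensor K-matrix on $M\otimes V$ is rational up to a scalar.

A *line* is the set of all fundamental modules with spectral parameter in one coset of $q^{\mathbb Z}$. Fix a $\theta$-stable union of lines $\Sigma$; the main case is the set of all fundamental modules. Call a simple $T\in\mathcal M$ **tempered** if $T\otimes L$ is simple for all $L\in\Sigma$ with $|e(L)|>1$. For a multiset $\mathbf m=\{L_1,\dots,L_n\}$ in $\Sigma$ with $0<e(L_1)\le\dots\le e(L_n)$, put
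$$\Delta(T,\mathbf m)=T\otimes L_1\otimes\cdots\otimes L_n .$$

**Theorem B (Langlands classification).**

1. For tempered $T$, the module $\Delta(T,\mathbf m)$ has a simple head.
2. Every simple object of $\mathcal M$ is this head for exactly one pair $(T,\mathbf m)$.
3. The head occurs once in $\Delta(T,\mathbf m)$, and the classes $[\Delta(T,\mathbf m)]$ form a basis of $K_0(\mathcal M)$.
4. Every tempered module is a quotient of some $C\otimes L_1\otimes\cdots\otimes L_r$, where $L_j\in\Sigma$ have exponent $0$ and $C\otimes L$ is simple for all $L\in\Sigma$ with $|e(L)|\ge1$.

In the case of "trivial framing", which [AP] expect for generic parameters, the classification becomes explicit.

**Theorem C (Drinfeld polynomials).** Suppose $M\otimes L$ is simple for all $L\in\Sigma$. Consider the Serre subcategory generated by the modules $M\otimes L_1\otimes\cdots\otimes L_n$ with $L_j\in\Sigma$. Its simple objects are in bijection with finite multisets of $\theta$-orbits in $\Sigma$. Its Grothendieck group is free of rank one over the polynomial ring $\mathbb Z[\Sigma/\theta]$.

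For any simple $M$, the hypothesis holds when $\Sigma$ avoids finitely many lines. Proposition 5.1 verifies it on self-dual lines in types AIII and split $C_n^{(1)}$, for trivial $M$ and general parameters.

Finally, let $(L_i)_{i\in J}$ be a finite enhanced datum in the sense of [AP], so that $\theta L_i\cong L_{\theta i}$. Call it **strong** if, for all $j\ge1$,
$$\mathfrak d(L_i,D^jL_{i'})=\delta_{ii'}\delta_{j1}\quad\text{and}\quad D^jL_i\text{ is simple over }B .$$
The invariant $\mathfrak d$ is recalled in §2.1, and the first condition is that of [KKOP]. The *boundary Hernandez–Leclerc category* $\mathcal M_J$ consists of the $B$-subquotients of modules in the image of the Kang–Kashiwara–Kim functor of the datum.

**Theorem D (Schur–Weyl equivalence).** Let $F$ be the functor of [AP] for a strong datum, on finite-dimensional modules over the completed orientifold KLR algebras $H_n$.

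1. $F$ is fully faithful on $H_n$-modules for every $n$.
2. If all $H_n$ have finite global dimension, then $F$ is exact, preserves simple modules, and is an equivalence of module categories $\bigoplus_nH_n\text{-mod}\simeq\mathcal M_J$.
3. This is the case when the quiver is of finite type $A$ and the total framing is at most one.

For general parameters this covers the bipartite example of [AP, §6.6] in quasi-split type AIII.

We do not classify the modules $C$ of Theorem B(4) in general. Nor do we treat the localization proposed in [AP] for data that are not strong, such as $A_\infty$.

### Sources of ideas

Section 3 adapts the R-matrix arguments of [KKKO] and [NT]; Mudrov used the latter for twisted Yangians. Section 4 is modelled on the root-module calculus of [KKOP] and on derivatives for classical $p$-adic groups (Jantzen, Mínguez, Atobe; see [At]). Section 5 factors an intertwiner into rank one pieces, as Speh and Vogan did. Section 6 realizes the restriction functors of orientifold KLR algebras as cokernels of K-matrices.

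## 2. Background

### 2.1 R-matrices

Let $V_z$ be the pullback of $V$ under the principal shift $E_i\mapsto zE_i$, $F_i\mapsto z^{-1}F_i$. We use $x=z^{-1}-z$ as a coordinate at $z=1$. A rational matrix is *primitive* if it is regular and nonzero at $z=1$. We choose primitive matrices with Laurent polynomial entries.

The dual has maps $\mathrm{ev}:DV\otimes V\to\mathbf 1$ and $\mathrm{coev}:\mathbf 1\to V\otimes DV$. Thus
$$\operatorname{Hom}_B(Y\otimes V,Y')=\operatorname{Hom}_B(Y,Y'\otimes DV).$$

The universal R-matrix gives natural isomorphisms $\mathbb R_{V,W}(z):V\otimes W_z\to W_z\otimes V$ over $\Bbbk((z))$. For simple $V,W$ the intertwiner is unique up to a scalar, and $\mathbb R_{V,W}=c_{V,W}(z)R_{V,W}(z)$ with $R_{V,W}$ primitive. Put $\mathbf r_{V,W}=R_{V,W}(1)$. Let $\mathfrak d(V,W)$ be the order of vanishing at $z=1$ of the scalar $R_{W,V}(1/z)R_{V,W}(z)$.

The following facts are in [KKKO], [KKOP]. The number $\mathfrak d$ is symmetric, $D$-invariant, and subadditive on composition factors of tensor products. It vanishes exactly when $\mathbf r_{V,W}$ is invertible. A module $L$ is *real* if $L\otimes L$ is simple. In that case we normalize $\mathbf r_{L,L}=1$, and $L\otimes V$ is simple exactly when $\mathfrak d(L,V)=0$.

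The *coefficients* of a linear map $f:Y\otimes W\to Y'\otimes W'$ are the maps $y\mapsto(1\otimes\xi)f(y\otimes w)$, for $w\in W$ and $\xi\in W'^*$. The map sending $w\otimes\xi$ to the corresponding coefficient of $R_{V,W}$ is a partial transpose of $R_{V,W}$. It is therefore a primitive intertwiner $W_z\otimes D^{-1}V\to D^{-1}V\otimes W_z$. This has two consequences.

**(R1)** The coefficients of $\mathbf r_{V,W}$ span $\operatorname{Hom}_\Bbbk(V,W)$ if $\mathfrak d(DW,V)=0$.

**(R2)** For real $L$, we have $\mathbf r_{DL,L}=\mathrm{coev}\circ\mathrm{ev}$. If also $\mathfrak d(L,DL)=1$, then $R_{L,DL}$ has elementary divisors $1,\dots,1,x$. Its cokernel over $\Bbbk[[x]]$ is then $\mathbf 1$, and $\ker\mathbf r_{L,DL}=\operatorname{im}(\mathrm{coev})$.

### 2.2 K-matrices

Let $\tau$ be the diagram involution of $B$ and $\omega$ the Chevalley involution. We use the twist automorphism $\psi$ of [AV1], [AV2] given by $\omega\tau$ composed with a rescaling of the Chevalley generators. The rescaling depends only on the parameters $\boldsymbol\gamma$ of $B$. Put $\theta V=\psi^*V$. Then
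$$\theta(V\otimes W)\cong\theta W\otimes\theta V,\quad \theta(V_z)=(\theta V)_{1/z},\quad\theta^2\cong\mathrm{id},\quad \theta D\cong D^{-1}\theta .$$
The map $\psi\otimes\psi$ sends the universal R-matrix to its flip. So $\mathfrak d$ is $\theta$-invariant, and we may normalize $c_{\theta W,\theta V}=c_{V,W}$.

We use the following theorem of Appel and Vlaar [AV2]. For $Y\in\mathcal M$ and $V\in\mathcal C$ there are isomorphisms of $B$-modules over $\Bbbk((z))$,
$$\mathbb K_{Y,V}(z):Y\otimes V_z\to Y\otimes\theta(V_z),$$
which are natural in $Y$ and $V$ and satisfy
$$\mathbb K_{Y\otimes W,V}(z)=\mathbb R_{\theta V,W}(z)\,\mathbb K_{Y,V}(z)\,\mathbb R_{W,V}(z),\tag{K1}$$
$$\mathbb K_{Y,V\otimes W}(z)=\mathbb K_{Y,W}(z)\,\mathbb R_{\theta V,W}(z^2)\,\mathbb K_{Y,V}(z).\tag{K2}$$
Each operator acts on the adjacent tensor factors indicated by its subscripts.

### 2.3 Fundamental modules

Label the fundamental modules $V_i(a)$ as in [FM]. Then $DV_i(a)=V_{i^*}(aq^\kappa)$, where $\kappa=\pm r^\vee h^\vee$. The set $Z_{ij}$ of ratios $b/a$ with $\mathfrak d(V_i(a),V_j(b))>0$ is a nonempty finite subset of $q^{\mathbb Z}$, stable under inversion. This is seen from the denominator formulas collected in [FO].

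Since $\psi$ acts on weights by an automorphism of the root system, $\theta V_i(a)=V_{i'}(c_i/a)$ for a diagram automorphism $i\mapsto i'$. Hence $Z_{i'j'}=(c_j/c_i)Z_{ij}$. Stability under inversion forces all $c_i$ to equal one constant $c$. Fix a valuation $v:\Bbbk^\times\to\mathbb Q$ extending the $q$-adic one, and define
$$e(V_i(a))=\bigl(v(a)-v(c)/2\bigr)/\kappa .$$

We use the commutativity of $K_0(\mathcal C)$ and three standard facts about fundamental modules.

**(F1)** If $\mathfrak d(L,L')>0$, then $L,L'$ lie on one line and $0<|e(L)-e(L')|\le1$. If $e(L')=e(L)+1$, then $\mathfrak d(L,L')=\delta_{L',DL}$. See [FM], [FO], [KKOP].

**(F2)** If $e(L_1)\le\dots\le e(L_n)$, then $L_1\otimes\cdots\otimes L_n$ has simple head $V(L_1,\dots,L_n)$, and its other composition factors have smaller highest weight. Every simple module arises this way. The product is simple if $\mathfrak d(L_i,L_j)=0$ for all $i,j$. See [AK], [Ch], [Ka].

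**(F3)** If $e(L)<e(L')$, every composition factor of $L\otimes L'$ other than the head has the form $V(L_1,\dots,L_r)$, $r\ge0$, where the $L_j$ lie on the line of $L$ and $e(L)<e(L_j)<e(L')$.

Fact (F3) follows from [FM, §6]: every non-highest monomial of $\chi_q(V_i(a))$ is right negative and involves only variables $Y_{j,aq^m}$ with $m>0$.

## 3. Heads and irreducibility

Call $L\in\mathcal C$ **admissible** if it is real and $\mathfrak d(DL,\theta L)=0$. By (F1), a fundamental $L$ is admissible in each of these cases:

- $e(L)>0$;
- $e(L)<-1$;
- $e(L)=0$ and $L\not\cong\theta L$.

**Lemma 3.1.** Let $X\in\mathcal M$ be simple and let $S\subset X\otimes V$ be a submodule.

(a) If $S\neq0$, then $(1\otimes\operatorname{Hom}_\Bbbk(V,V'))S=X\otimes V'$ for every vector space $V'$.

(b) If $S$ is proper, then $(S\otimes DV)\cap(X\otimes\operatorname{im}\mathrm{coev})=0$.

*Proof.* (a) The smallest subspace $X_0$ with $S\subset X_0\otimes V$ is the image of the $B$-map $S\otimes D^{-1}V\to X$. So $X_0=X$.

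(b) The module $X\otimes\operatorname{im}\mathrm{coev}$ is simple. If it lay in $S\otimes DV$, then $S$ would contain $X\otimes V$. ∎

**Lemma 3.2.** Let $X$ be simple, $L$ admissible, and $f:X\otimes L\to X\otimes\theta L$ a $B$-map. Suppose $(1\otimes\mathbf r_{\theta L,L})(f\otimes1)$ sends $S\otimes L$ into $S\otimes\theta L$ for every submodule $S\subset X\otimes L$. Then every proper submodule lies in $\ker f$.

*Proof.* Taking coefficients and using (R1) gives $(1\otimes\operatorname{Hom}_\Bbbk(\theta L,L))f(S)\subset S$. If $f(S)\ne0$, Lemma 3.1(a) gives $S=X\otimes L$. ∎

**Proposition 3.3.** Let $X$ be simple and $L$ real. Then $X\otimes L_a$ is simple for all but finitely many $a$. The intertwiner $X\otimes L_z\to X\otimes\theta(L_z)$ is unique up to a scalar and can be chosen rational.

*Proof.* Write $\mathbb K_{X,L}=\sum f_\alpha K_\alpha$, with rational matrices $K_\alpha$ and series $f_\alpha$ linearly independent over $\Bbbk(z)$. The polynomial $\det\sum t_\alpha K_\alpha$ is nonzero. So there is a $\Bbbk(z)$-linear functional $\ell$ on $\Bbbk((z))$ such that $K=\ell(\mathbb K_{X,L})$, computed entrywise, is invertible. It is again an intertwiner.

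By (K1) and naturality, the operator
$$R_{\theta L,L}(za)\,\mathbb K_{X,L}(z)\,R_{L,L}(z/a)$$
sends $S\otimes L$ into $(S\otimes\theta L)((z))$ for every submodule $S\subset X\otimes L_a$. Applying $\ell$, the same holds with $K$ in place of $\mathbb K_{X,L}$.

For all but finitely many $a$, the module $L_a$ is admissible and the matrices $K(a)$ and $R_{\theta L,L}(a^2)$ are defined and invertible. Setting $z=a$ and applying Lemma 3.2 shows that $X\otimes L_a$ is simple. By Burnside's theorem, $X\otimes L_z$ is absolutely simple over $\Bbbk(z)$. Schur's lemma gives the last claim. ∎

Let $K_{X,L}(z)$ be the primitive intertwiner and put $\mathbf k_{X,L}=K_{X,L}(1)$. Let $\mathfrak d(X,L)=\mathfrak d(X,\theta L)$ be the order of vanishing at $z=1$ of the scalar $K_{X,\theta L}(1/z)K_{X,L}(z)$. It is zero exactly when $\mathbf k_{X,L}$ is invertible, in particular when $X\otimes L$ is simple. It is positive for only finitely many fundamental $L$.

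For $Y=X\otimes W_1\otimes\cdots\otimes W_n$ with simple factors, define
$$\mathcal K_{Y,L}(z)=R_{\theta L,W_n}\cdots R_{\theta L,W_1}\,K_{X,L}\,R_{W_1,L}\cdots R_{W_n,L}.\tag{3.1}$$
This operator is regular at $z=1$ and, by (K1), proportional to $\mathbb K_{Y,L}$. It therefore induces operators on all subquotients of $Y$.

Let $Z$ be a composition factor of $X\otimes W$, with $W$ simple. The operators induced on $Z$ by $\mathcal K_{X\otimes W,L}$ and $\mathcal K_{X\otimes W,\theta L}$ are regular multiples of $K_{Z,L}$ and $K_{Z,\theta L}$. Composing them gives
$$\mathfrak d(Z,L)\le\mathfrak d(X,L)+\mathfrak d(W,L)+\mathfrak d(W,\theta L).\tag{3.2}$$
The inequality is **strict** if either induced operator vanishes at $z=1$.

Call a pair $(Y,V)\in\mathcal M\times\mathcal C$ **regular** if $\mathbb K_{Y,V}$ is a scalar multiple of a rational matrix that is regular and invertible at $z=1$. Regularity passes to subquotients in both variables. For $X$ simple and $L$ real, it means $\mathfrak d(X,L)=0$.

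**Theorem 3.4.** Let $X$ be simple and $L$ admissible.

(a) The image of $\mathbf k_{X,L}$ is simple. It is the head of $X\otimes L$ and the socle of $X\otimes\theta L$. Each of these two products is simple exactly when $\mathfrak d(X,L)=0$.

(b) If $0\ne S\subset X\otimes\theta L$ is a submodule and $(S,L)$ is regular, then $S$ is the socle.

*Proof.* We have $\mathcal K_{X\otimes L,L}(1)=(1\otimes\mathbf r_{\theta L,L})(\mathbf k_{X,L}\otimes1)$. By Lemma 3.2, $\ker\mathbf k_{X,L}$ is the unique maximal submodule of $X\otimes L$.

Next consider
$$g=\mathcal K_{X\otimes\theta L,L}(1)=(\mathbf k_{X,L}\otimes1)(1\otimes\mathbf r_{\theta L,L}).$$
By (R1), its coefficients span $\mathbf k_{X,L}\circ(1\otimes\operatorname{Hom}_\Bbbk(\theta L,L))$. They preserve every nonzero submodule $S\subset X\otimes\theta L$. By Lemma 3.1(a), their images on $S$ span $\operatorname{im}\mathbf k_{X,L}$. So $S\supset\operatorname{im}\mathbf k_{X,L}$, which proves (a).

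This also shows that $g$ is nonzero on $S\otimes L$. If $(S,L)$ is regular, then $g:S\otimes L\to S\otimes\theta L$ must be bijective. Its image lies in $\operatorname{im}\mathbf k_{X,L}\otimes\theta L$, which proves (b). ∎

Self-dual fundamental modules are not admissible. For them we use the next Taylor coefficient.

**Lemma 3.5.** Let $X$ be simple and let $L\cong\theta L$ be fundamental. If $\mathbf k_{X,L}$ is a scalar, then $X\otimes L$ is simple.

*Proof.* Identify $\theta L$ with $L$. Write $R_{L,L}=1+x\dot R+\cdots$ and $K_{X,L}=1+x\dot K+\cdots$. The first-order term of $\mathcal K_{X\otimes L,L}$ is $\dot K\otimes1+2(1\otimes\dot R)$. So every submodule of $X\otimes L$ is stable under $1\otimes(\mathrm{id}\otimes\phi)(\dot R)$, for each $\phi\in\operatorname{End}_\Bbbk(L)^*$ with $\phi(1)=0$.

The map $\rho:\phi\mapsto(\mathrm{id}\otimes\phi)(R_{L,L})$ is the primitive R-matrix of $L$ and $D^{-1}L$. Since $\mathfrak d(L,D^{-1}L)=1$, the matrix $x\rho^{-1}$ is regular. For any $u\in\operatorname{End}_\Bbbk L$ we can therefore write $xu=\rho(\phi_0+x\phi_1+\cdots)$. This gives
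$$\phi_0(1)=0,\qquad u=\phi_1(1)\,\mathrm{id}+(\mathrm{id}\otimes\phi_0)(\dot R).$$
Thus every submodule is stable under $1\otimes\operatorname{End}_\Bbbk L$. Apply Lemma 3.1(a). ∎

**Proof of Theorem A.** We prove (2) by induction on $n$. Remove one factor $L$, chosen below, and let $V'$ be the simple module attached to the others. Then $X=M\otimes V'$ is simple, $\mathfrak d(M,L)=0$, and $\mathfrak d(V',\theta L)=0$. Put $V=V(L_1,\dots,L_n)$.

*Some exponent is positive.* Take $L$ of largest exponent. In
$$\mathcal K_{X,L}(1)=\mathbf r_{\theta L,V'}\,\mathbf k_{M,L}\,\mathbf r_{V',L},$$
the two left factors are invertible. So this map is nonzero and is $\mathbf k_{X,L}$. By Theorem 3.4, $M\otimes\operatorname{im}\mathbf r_{V',L}$ is simple. Hence $\operatorname{im}\mathbf r_{V',L}$ is a simple quotient of $V'\otimes L$, and it is $V$ by (F2).

*Some exponent is negative.* Take $L$ of smallest exponent, so that $\theta L$ is admissible. The map $\mathbf r_{L,V'}\mathbf k_{M,\theta L}\mathbf r_{V',\theta L}$ is $\mathbf k_{X,\theta L}$. Its image $M\otimes\operatorname{im}\mathbf r_{L,V'}$ is simple, and $\operatorname{im}\mathbf r_{L,V'}\cong V$ by (F2).

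*All exponents are zero.* Then $V=V'\otimes L$ and $\mathbf k_{X,L}$ is invertible. If $L\not\cong\theta L$, apply Theorem 3.4. Otherwise $\mathbf k_{M,L}$ is a scalar by Schur's lemma. So $\mathbf k_{X,L}=\mathbf r_{L,V'}\mathbf k_{M,L}\mathbf r_{V',L}$ is a scalar, and Lemma 3.5 applies.

This proves (2). By Proposition 3.3, its hypotheses hold for all but finitely many shifts of any $V$. Rationality follows as in that proposition, which proves (3).

Sufficiency in (1) follows from (2) and (F2). Conversely, suppose the product is simple. Then $L_1\otimes\cdots\otimes L_n$ is simple, so its factors may be permuted. Hence $M\otimes L_i$, $L_i\otimes L_j$ and $M\otimes L_i\otimes L_j$ are simple. Since $M\otimes L_i\cong M\otimes\theta L_i$, the module $\theta L_i\otimes L_j$ is simple too. ∎

## 4. The Langlands classification

**Lemma 4.1.** Let $N$ be real, with $\mathfrak d(N,DN)=1$ and $\mathfrak d(D^jN,\theta N)=0$ for all $j\ge0$. Let $Y$ be simple and let $X\subset Y\otimes N$ be a simple submodule.

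(a) If $\mathfrak d(Y,N)=0$, then $\mathfrak d(X,DN)>0$.

(b) If $\mathfrak d(Y,N)>0$, then $\mathfrak d(X,N)<\mathfrak d(Y,N)$. If moreover $\mathfrak d(Y,DN)=0$, then $\mathfrak d(X,DN)=0$.

*Proof.* Both $N$ and $DN$ are admissible.

(a) Here $X=Y\otimes N$. Since $N\otimes DN$ is not simple, neither is $X\otimes DN$. Apply Theorem 3.4.

(b) Here $X$ is proper, so $X\subset\ker\mathbf k_{Y,N}$. Thus $\mathcal K_{Y\otimes N,N}(1)$ vanishes on $X\otimes N$, and (3.2) is strict.

Suppose also $\mathfrak d(Y,DN)=0$. By (R2), the map $\mathcal K_{Y\otimes N,DN}(1)=\mathbf r_{\theta DN,N}\mathbf k_{Y,DN}\mathbf r_{N,DN}$ has kernel $Y\otimes\operatorname{im}\mathrm{coev}$. By Lemma 3.1(b), it is injective on $X\otimes DN$. ∎

The lemma applies to every fundamental $N$ with $e(N)\ge1$. The main step is that lowering the outermost singularity creates none further out.

**Lemma 4.2.** Let $N\in\Sigma$ have $e(N)\ge1$. Let $Y$ be simple, with $\mathfrak d(Y,N)>0$ and $\mathfrak d(Y,N')=0$ for all $N'\in\Sigma$ with $e(N')>e(N)$. Then every simple $X\subset Y\otimes N$ also has $\mathfrak d(X,N')=0$ for these $N'$.

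*Proof.* By Lemma 4.1(b), $\mathfrak d(X,DN)=0$. Suppose the claim fails, and take a counterexample $N'$ of smallest exponent. By (3.2), $\mathfrak d(N,N')>0$.

Let $W$ be a simple submodule of $N\otimes N'$. It lies in the radical, so (F3) gives $W=V(N_1,\dots,N_r)$ with $e(N)<e(N_j)<e(N')$. By minimality, $\mathfrak d(X,N_j)=0$ for all $j$.

The inclusion of $W$ gives a nonzero map $DN\otimes W\to N'$. So $N'$ is a subquotient of
$$V=DN\otimes N_1\otimes\cdots\otimes N_r .$$
Every factor of $V$ forms a regular pair with $X$. All factors have exponent greater than $1$, so the R-matrices in (K2) are invertible at $z=1$ up to scalars. Hence $(X,V)$ is regular, and so is $(X,N')$. This is a contradiction. ∎

For $L\in\Sigma$ with $e(L)>0$, both $L$ and $\theta DL$ are admissible. For simple modules, define
$$\tilde f_LX=\operatorname{hd}(X\otimes L),\qquad\tilde e_LY=\operatorname{soc}(Y\otimes DL),\qquad\varepsilon_L(X)=\mathfrak d(X,DL).$$
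By Theorem 3.4 and adjunction, $\tilde f_L$ and $\tilde e_L$ are inverse bijections on the set of simple modules.

For $t\ge0$, let $\mathrm{Irr}_t$ be the set of simple $X$ with $\varepsilon_L(X)=0$ whenever $e(L)>t$. Then $\mathrm{Irr}_0$ is the set of tempered modules.

**Lemma 4.3.** Let $e(L)=e(L')=t>0$ and $X\in\mathrm{Irr}_t$. All composition factors of $X\otimes L$ lie in $\mathrm{Irr}_t$, and
$$\varepsilon_{L'}(\tilde f_LX)=\varepsilon_{L'}(X)+\delta_{LL'}.$$
Each composition factor $Z$ of $\operatorname{rad}(X\otimes L)$ satisfies $\varepsilon_{L'}(Z)\le\varepsilon_{L'}(X)$.

*Proof.* By (3.2) and (F1), every composition factor $Z$ satisfies $\varepsilon_{L''}(Z)\le\varepsilon_{L''}(X)+\delta_{LL''}$ whenever $e(L'')\ge t$.

Put $Y=\tilde f_LX$, so that $X\subset Y\otimes DL$. Then (3.2) gives $\varepsilon_{L'}(X)\le\varepsilon_{L'}(Y)$. Since $\mathfrak d(X,D^2L)=0$, Lemma 4.1(a) forces $\varepsilon_L(Y)>0$. Lemma 4.1(b) then gives $\varepsilon_L(X)<\varepsilon_L(Y)$. This proves the equality.

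By (R2), the image of $\mathcal K_{X\otimes L,\theta DL}(1)$ lies in $X\otimes\operatorname{im}\mathrm{coev}$. By Lemma 3.1(b), this map kills $\operatorname{rad}(X\otimes L)\otimes\theta DL$. So the bound for $\varepsilon_L(Z)$ is strict on the radical. ∎

The inductions below terminate for the following reason. Suppose $\kappa$ divides $m$, and all fundamental $N$ with $\mathfrak d(Y,N)>0$ have exponent in $\frac1m\mathbb Z$. By (3.2) and (F1), composition factors of $Y\otimes L$ have the same property whenever $e(L)\in\frac1m\mathbb Z$. Such an $m$ exists for any finite set of simple modules.

**Proof of Theorem B.**

(1) We use induction on $n$. Write $\Delta(T,\mathbf m)=\Delta'\otimes P$, where $P$ is the product of the factors of largest exponent $t$. By (F1) and (F2), $P$ is real, and both $P$ and $\theta DP$ are admissible.

The pair $(\Delta',\theta DP)$ is regular. To see this, expand its K-matrix by (K1) and (K2). The K-matrices of $T$ that occur are regular because $T$ is tempered. Every R-matrix that occurs joins two exponents differing by more than $1$.

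Let $\Delta'\otimes P\to Y$ be a simple quotient. By Theorem 3.4(b), the adjoint map $\Delta'\to Y\otimes DP$ has simple image. So the quotient map factors through $\operatorname{hd}(\Delta')\otimes P$. This has a simple head by induction and Theorem 3.4(a). Hence
$$\operatorname{hd}\Delta(T,\mathbf m)=\tilde f_{L_n}\cdots\tilde f_{L_1}T .$$

(2) Let $Y$ be simple and not tempered. Choose $L$ of largest exponent $t$ with $\varepsilon_L(Y)>0$. By Lemma 4.2, $\tilde e_LY\in\mathrm{Irr}_t$. By Lemma 4.3, passing to $\tilde e_LY$ lowers
$$n_t=\sum_{e(L')=t}\varepsilon_{L'}$$
by one. Iterating, we reach a tempered module through weakly decreasing exponents. This proves existence.

Conversely, let $Y=\operatorname{hd}\Delta(T,\mathbf m)$ with $\mathbf m$ nonempty. By Lemma 4.3, $t=e(L_n)$ is the largest exponent at which some $\varepsilon_L(Y)$ is positive. For $e(L)=t$, the number $\varepsilon_L(Y)$ is the multiplicity of $L$ in $\mathbf m$. Removing these factors by the $\tilde e_L$ and repeating recovers $(T,\mathbf m)$.

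(3) Order multisets lexicographically by their numbers of members at each exponent, starting from the largest. We claim that every composition factor of $\operatorname{rad}\Delta(T,\mathbf m)$ has a multiset smaller than $\mathbf m$.

Write $\Delta(T,\mathbf m)=\Delta'\otimes P$ as in (1), where $P$ has $r$ factors. Let $X$ be a composition factor of $\Delta'$. By Lemma 4.3, all composition factors of $X\otimes P$ lie in $\mathrm{Irr}_t$. The head has $n_t=r$, and the others have $n_t<r$. The multiset of the head is that of $X$ together with the factors of $P$. The claim follows by induction on $n$.

The order is well founded on multisets with exponents in $\frac1m\mathbb Z_{>0}$. So this unitriangularity proves (3).

(4) Let $T$ be tempered, with $\mathfrak d(T,N)>0$ for some $N\in\Sigma$ of exponent $1$. Choose a simple $X\subset T\otimes N$. Then $T$ is a quotient of $X\otimes D^{-1}N$, and $X$ is tempered by Lemma 4.2. By Lemma 4.1(b) and (3.2), the sum of $\mathfrak d(\cdot,N')$ over $N'\in\Sigma$ of exponent $1$ is smaller for $X$ than for $T$. Iterate until it is zero, and apply Theorem 3.4. ∎

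## 5. Trivial framing

**Proof of Theorem C.** Given a multiset $\mathbf m$ of $\theta$-orbits, choose representatives with $0\le e(L_1)\le\dots\le e(L_n)$. Put $\Delta_j=M\otimes L_1\otimes\cdots\otimes L_j$, and let $L_1,\dots,L_r$ be the factors of exponent zero.

The module $T=\Delta_r$ is simple by Theorem A and tempered by (3.2). Since $K_0(\mathcal C)$ is commutative and $M\otimes L\cong M\otimes\theta L$, the class of a product $M\otimes L_1\otimes\cdots\otimes L_n$ depends only on its multiset of orbits. So $T$ and $S(\mathbf m)=\operatorname{hd}\Delta_n$ depend only on $\mathbf m$.

*The $S(\mathbf m)$ are distinct.* By Theorem B, it suffices to recover the orbits of $L_1,\dots,L_r$ from $T$. Take $L\in\Sigma$ of exponent zero and put $N=DL$.

The operator $\mathcal K_{T,N}$ of (3.1) has one singular factor for each $L_j\cong L$ and one for each $L_j\cong\theta L$. By (R2), the cokernel of such a factor over $\Bbbk[[x]]$ is the product $T$ with $L_j$ omitted. This module is simple and tempered.

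If $\mathcal K_{T,N}(1)$ were zero, then $T\otimes\theta N$ would be a quotient of $\operatorname{coker}\mathcal K_{T,N}$. But its socle $\tilde f_NT$ is not tempered. Hence $\mathcal K_{T,N}$ is primitive. The length of its cokernel is therefore an invariant of $T$, and it determines the multiplicity of the orbit of $L$.

*The $S(\mathbf m)$ exhaust the simple objects.* Let $|\mathbf m|$ be the pairing of the highest weight of $L_1\otimes\cdots\otimes L_n$ with $2\rho^\vee$. It does not depend on the representatives. We show that each composition factor $Z$ of $\operatorname{rad}\Delta_n$ occurs in a product with smaller $|\mathbf m|$. Induction then proves exhaustion and unitriangularity, and hence the theorem.

For some $j>r$, the module $Z$ occurs in $\ker\mathbf k_{X,L_j}\otimes L_{j+1}\otimes\cdots\otimes L_n$, where $X=\operatorname{hd}\Delta_{j-1}$. The modules $X\otimes L_j$ and $X\otimes\theta L_j$ have the same traces, because their generic shifts are isomorphic. So the kernel and cokernel of $\mathbf k_{X,L_j}$ have the same composition factors.

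The map $\mathcal K_{\Delta_{j-1},L_j}(1)$ induces a multiple of $\mathbf k_{X,L_j}$, so its cokernel surjects onto $\operatorname{coker}\mathbf k_{X,L_j}$. It is a composite of the invertible map $\mathbf k_{M,L_j}$ and maps $\mathbf r_{L,L'}$ with $e(L)\le e(L')$. By (F2), all composition factors of $\operatorname{coker}\mathbf r_{L,L'}$ have smaller highest weight than $L\otimes L'$. This proves the assertion. ∎

**Proposition 5.1.** Let $B$ be quasi-split of type AIII with $\tau(0)=0$, or split of type $C_n^{(1)}$. Fix all parameters except the free parameter $\sigma_0$. Then each fundamental module is simple over $B$ for all but finitely many $\sigma_0$.

So for countable $\Sigma$, Theorem C applies to $M=\mathbf 1$ for all but countably many $\sigma_0$.

*Proof.* The algebra $B$ contains $K_jK_{\tau j}^{-1}$ and elements $B_j=F_j+b_jE_{\tau j}K_j^{-1}+\sigma_jK_j^{-1}$ with $b_j\ne0$. Irreducibility is an open condition in $\sigma_0^{-1}$, and $\sigma_0^{-1}B_0$ specializes to $K_0^{-1}$. It suffices to show that the algebra $A\subset\operatorname{End}_\Bbbk L$ generated by $K_0$, the $K_jK_{\tau j}^{-1}$ and the $B_j$ with $j\neq0$ acts irreducibly.

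Suppose $K_l\in A$, and let $j\notin\{0,l,\tau l\}$ be adjacent to $l$. Conjugation by $K_lK_{\tau l}$ has distinct eigenvalues on the three summands of $B_j$, and likewise for $B_{\tau j}$. Hence $F_j$ and $E_jK_j^{-1}$ lie in $A$. A $q$-commutator of these is a nonzero multiple of $1-K_j^{-2}$. The eigenvalues of $K_j$ are powers of $q$, so $K_j\in A$. The same holds for $\tau j$.

By connectedness, $A$ contains the image of $U_q(\mathfrak g)$. In types $A$ and $C$, this acts irreducibly on every fundamental module. ∎

## 6. The Schur–Weyl equivalence

### Setup

The Weyl group $W_n$ of type $B_n$ acts on $\mathsf S=\Bbbk[[x_1,\dots,x_n]]$ by signed permutations. It acts on $J^n$, with $s_0$ applying $\theta$ to the first entry. Put $\alpha_0=x_1$ and $\alpha_j=x_j-x_{j+1}$.

Let $H_n$ be the direct sum of the completed orientifold KLR algebras on $n$ strands. It is generated by $\mathsf S'=\bigoplus_{\nu\in J^n}\mathsf Se_\nu$ and $\tau_0,\dots,\tau_{n-1}$. Put
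$$\hat L_i=(L_i)_z[[x]],\qquad\mathcal P_\nu=\hat L_{\nu_1}\hat\otimes\cdots\hat\otimes\hat L_{\nu_n},\qquad\mathcal P=\bigoplus_\nu\mathcal P_\nu ,$$
where the $a$-th factor has variables $z_a,x_a$. Up to a change of coordinate, these completions do not depend on the choice of grading shift. We use two facts from [AP, §5 and Theorem 7.2.1].

**(H1)** $H_n$ is free over $\mathsf S'$ on either side, with basis $\tau_w$ ($w\in W_n$). Modulo shorter terms, $\tau_wf=w(f)\tau_w$, and $\tau_v\tau_w$ equals $\tau_{vw}$ if lengths add and $0$ otherwise.

**(H2)** $\mathcal P$ is a $(B,H_n)$-bimodule. Put $\varphi_je_\nu=\tau_je_\nu$ if $s_j\nu\ne\nu$, and $\varphi_je_\nu=(1+\alpha_j\tau_j)e_\nu$ otherwise. Then $\varphi_jf=s_j(f)\varphi_j$. Up to a unit, $\varphi_j$ acts by a primitive R-matrix for $j>0$ and a primitive K-matrix for $j=0$.

In particular, $\varphi_j$ is nonzero modulo $\alpha_j$ and invertible away from $\alpha_j=0$. Condition (Q4) of [AP] is not needed for these facts.

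The functor is $F(Q)=\mathcal P\otimes_{H_n}Q$. The category $\mathcal M_J$ consists of the subquotients of finite sums of modules $\mathcal P_\nu/\mathfrak m^r\mathcal P_\nu$, where $\mathfrak m$ is the maximal ideal of $\mathsf S$. Every finite-dimensional $H_n$-module has a presentation by finite sums of the modules
$$Q_{\nu,r}=H_ne_\nu\otimes_{\mathsf S}\mathsf S/\mathfrak m^r .$$

Fix $i\in J$ and put $N=DL_i$, which is admissible. For $Y\in\mathcal M$, define
$$\mathcal H(Y)=Y\otimes N_z((x))/N_z[[x]],$$
and define $\mathcal H'(Y)$ in the same way with $\theta(N_z)$. The residue pairing identifies $\mathcal H(Y)$ with the linear maps $\hat L_i\to Y$ that kill some $x^r\hat L_i$.

### Step 1: a vanishing statement

We claim that
$$\operatorname{Hom}_B(Y',\mathcal H'(Y))=0\qquad\text{for }Y,Y'\in\mathcal M_J.\tag{6.1}$$
It suffices to exclude an inclusion $Y'\subset Y\otimes\theta N$ with $Y,Y'$ simple. By Theorem 3.4, it would give $Y'=\operatorname{hd}(Y\otimes N)$, and so $Y\subset Y'\otimes D^2L_i$. Strongness and (3.2) give $\mathfrak d(Y',D^2L_i)=\mathfrak d(Y,D^3L_i)=0$. This contradicts Lemma 4.1(a).

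### Step 2: the cokernel of the K-matrix

On $\mathcal P_\nu\otimes N$, consider
$$\mathcal K_\nu=R_{\theta N,L_{\nu_n}}(zz_n)\cdots R_{\theta N,L_{\nu_1}}(zz_1)\,K_{\mathbf 1,N}(z)\,R_{L_{\nu_1},N}(z/z_1)\cdots R_{L_{\nu_n},N}(z/z_n).$$
On finite-dimensional truncations, (K1) shows that $\mathbb K$ equals $\mathcal K_\nu$ multiplied by
$$c_0(z)\prod_{a=1}^n c_{L_{\nu_a},N}(z/z_a)\,c_{L_{\theta\nu_a},N}(zz_a),$$
where $c_0$ does not depend on $\nu$. This factor is invertible and $W_n$-invariant, so its coefficients are central in $H_n$. Since $\mathbb K$ is natural, $\mathcal K=\bigoplus_\nu\mathcal K_\nu$ commutes with $H_n$.

For a finite-dimensional $H_n$-module $Q$, we obtain a natural $B[[x]]$-linear map
$$\mathcal K:F(Q)\otimes N_z[[x]]\to F(Q)\otimes\theta(N_z)[[x]].$$
It is invertible after inverting $x$, because the determinant of each factor is nonzero modulo $\mathfrak m$. Let $\mathcal E(Q)$ be its cokernel. The functor $\mathcal E$ is right exact, and the snake lemma gives
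$$\mathcal E(Q)=\ker\bigl(\mathcal K:\mathcal H(FQ)\to\mathcal H'(FQ)\bigr).$$
By (6.1), for $Y'\in\mathcal M_J$,
$$\operatorname{Hom}_B(Y',\mathcal H(FQ))=\operatorname{Hom}_B(Y',\mathcal E(Q)).\tag{6.2}$$
For $n=0$ we have $\mathcal E=0$, since $N$ is simple over $B$.

Let $E_iQ=\bigoplus_{\nu_n=i}e_\nu Q$, a module over $H_{n-1}[[x_n]]$. Define
$$\eta:F(E_iQ)\to\mathcal H(FQ),\qquad\eta(p\otimes m)(l)=(p\otimes l)\otimes m .$$
This is a $B$-map intertwining $x_n$ and $x$. By (6.2), it lands in $\mathcal E(Q)$.

### Step 3: $\eta$ is an isomorphism onto $\mathcal E(Q)$

By right exactness, it suffices to treat $Q=Q_{\nu,r}$. Passing to the limit over $r$ gives an $\mathsf S$-linear map $\eta:\Gamma_1\to\Gamma_2$, whose reductions modulo $\mathfrak m^r$ are the maps in question. We show that $\Gamma_1$ and $\Gamma_2$ are free of equal rank and that $\det\eta$ is a unit. Put
$$\mathcal Y=\{x_a:\nu_a=i\}\cup\{-x_a:\nu_a=\theta i\},\qquad d=\frac{\prod_a\dim L_{\nu_a}}{\dim L_i}.$$
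Let $\mathcal V$ be the product of the differences $y-y'$ over unordered pairs of distinct elements of $\mathcal Y$.

*The target.* We have $\Gamma_2=\operatorname{coker}\mathcal K_\nu$ over $\mathsf S[[x]]$. By strongness, the singular factors of $\mathcal K_\nu$ are indexed by $\mathcal Y$. By (R2), they give a filtration of $\Gamma_2$ whose $y$-th quotient is $\mathsf S$-free of rank $d$, with $x$ acting as $y$. Write $\prec$ for the order of this filtration.

The eigenspace $\Gamma_2^y=\ker(x-y)$ has rank $d$ and injects into the $y$-th quotient. Applying $\prod_{y'\prec y}(x-y')$ to lifts shows that
$$\text{its image contains }\prod_{y'\prec y}(y-y')\text{ times that quotient.}\tag{6.3}$$

*The source.* The shortest representatives $u$ of $W_{n-1}\backslash W_n$, listed by length, have
$$u^{-1}(x_n)=x_n,\dots,x_1,-x_1,\dots,-x_n .$$
The sequence $u\nu$ ends in $i$ exactly when $y=u^{-1}(x_n)$ lies in $\mathcal Y$. For such $u$, write $u\nu=(\mu,i)$ and $\mathcal P^y=\mathcal P_\mu[[x_n]]$. By (H1),
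$$\Gamma_1=\bigoplus_{y\in\mathcal Y}\mathcal P^y\otimes\tau_u .$$
As a right $\mathsf S$-module, it is filtered by the length of $u$, with free quotients of rank $d$.

Let $\varphi_u$ be the product of the $\varphi_j$ along the reduced word of $u$. Up to scalars, the inversions of $u$ are the roots $y-y'$ with $y'$ earlier than $y$ in the list above. The reflection in such a root fixes $\nu$ exactly when $y'\in\mathcal Y$. So, up to a nonzero constant and shorter terms,
$$\varphi_ue_\nu=\tau_u\prod_{y'\in\mathcal Y\text{ earlier than }y}(y-y')\,e_\nu .$$
Put $\Gamma_0^y=\mathcal P^y\otimes\varphi_u$ and $\Gamma_0=\bigoplus_y\Gamma_0^y$. The inclusion $\Gamma_0\subset\Gamma_1$ then has determinant $\mathcal V^d$, up to a unit.

*Comparison.* We have $\eta(\Gamma_0^y)\subset\Gamma_2^y$, and we claim that $\eta$ identifies these modules. Both are torsion-free of rank $d$, and $\mathsf S$ is factorial. So it suffices to prove, for each prime element $\pi\in\mathsf S$ and each $p\in\mathcal P^y$,
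$$(p\otimes L_i)\varphi_u\subset\pi\mathcal P_\nu\ \Longrightarrow\ p\otimes\varphi_u\in\pi\Gamma_0^y .\tag{6.4}$$

Let $\mathbb F$ be the fraction field of $\mathsf S/\pi$. If $\pi$ is not associated to an inversion of $u$, then $\varphi_u$ is invertible over $\mathbb F$, and (6.4) is clear.

Otherwise, (H2) shows that one factor of $\varphi_u$ is nonzero over $\mathbb F$ and all the others are invertible. So $\varphi_u\ne0$ over $\mathbb F$. By adjunction, the vectors $p$ with $(p\otimes L_i)\varphi_u=0$ form a proper $B$-submodule of $\mathcal P^y\otimes_{\mathsf S}\mathbb F$.

Write $y=\pm x_a$. Every inversion of $u$ involves $x_a$, so the other variables remain independent modulo $\pi$. Thus $\mathcal P^y\otimes_{\mathsf S}\mathbb F$ is a tensor product of real modules with independent spectral variables. It is absolutely simple over $B$, by repeated use of Proposition 3.3 and Burnside's theorem. The proper submodule is therefore zero, which proves (6.4).

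Now (6.3) shows that the determinant of $\Gamma_0\to\Gamma_2$ divides $\mathcal V^d$. It equals $\mathcal V^d\det\eta$ up to a unit. Hence $\det\eta$ is a unit.

### Step 4: proof of Theorem D(1)

We show that $F$ is bijective on $\operatorname{Hom}(Q_1,Q)$ whenever $Q_1$ has at least as many strands as $Q$. This Hom space is zero by definition if the numbers differ. We use induction on the number of strands of $Q_1$; the case of no strands is trivial.

By presentations, we may assume that $Q_1$ is induced from $Q'\boxtimes\Bbbk[x]/x^r$, with last colour $i$. Then $F(Q_1)=F(Q')\otimes\hat L_i/x^r$. Write $[x^r]$ for the part killed by $x^r$. Adjunction, the induction hypothesis, Step 3 and (6.2) give
$$\begin{aligned}\operatorname{Hom}(Q_1,Q)&=\operatorname{Hom}(Q',E_iQ)[x^r]=\operatorname{Hom}_B(FQ',FE_iQ)[x^r]\\&=\operatorname{Hom}_B(FQ',\mathcal H(FQ))[x^r]=\operatorname{Hom}_B(FQ_1,FQ).\end{aligned}$$
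By the definition of $\eta$, this bijection is the map induced by $F$.

### Step 5: proof of Theorem D(2)

*Exactness.* This follows the argument of [KKK]. Let $t:H_n\to\mathsf S'$ take the left coefficient of the longest basis element. By (H1), the pairing $t(ab)$ is unitriangular. So coinduction from $\mathsf S'$ is isomorphic to induction twisted by the longest element.

Every finite-dimensional $Q$ therefore embeds in a finite-dimensional module induced from $\mathsf S'$. A simple $Q$ embeds in some $Q_{\nu,1}$.

Induced modules have no higher Tor with $\mathcal P$, because $\mathcal P$ is projective over $\mathsf S'$. Iterating the embeddings gives, for every $j$, a module $Q^{(j)}$ with
$$\operatorname{Tor}_1(\mathcal P,Q)\cong\operatorname{Tor}_{j+1}(\mathcal P,Q^{(j)}).$$
Finite global dimension makes this zero. So $F$ is exact.

*Simple modules.* We use induction on $n$. Let $Q$ be simple, with $n\ge1$. By Step 4, $F(Q)\ne0$. Let $Z\subset F(Q)$ be a simple submodule. By exactness, $Z\subset L_{\nu_1}\otimes\cdots\otimes L_{\nu_n}$ for some $\nu$.

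Take $i=\theta\nu_n$, so that $\theta N=D^{-1}L_{\nu_n}$. Adjunction gives a nonzero map
$$Z\otimes\theta N\to L_{\nu_1}\otimes\cdots\otimes L_{\nu_{n-1}}.$$
If $Z\otimes\theta N$ were simple, it would lie in $\mathcal M_J$, contrary to (6.1). Hence $\mathfrak d(Z,N)>0$.

The centre acts on $Q$ by scalars, so on $F(Q)$ the operator $\mathcal K$ is proportional to $\mathbb K$. It therefore restricts to $Z$, where it is not invertible at $z=1$. Thus $\mathcal H(Z)\cap\mathcal E(Q)\ne0$.

By Step 3, exactness and induction, this intersection contains $F(Q')$ for a simple $H_{n-1}$-module $Q'$. Adjunction gives a surjection $F(Q')\otimes\hat L_i/x^r\to Z$ for some $r$. By Step 4, its composite with $Z\subset F(Q)$ is $F(f)$ for a nonzero map $f$ into $Q$. Since $f$ is surjective, $Z=F(Q)$.

*The equivalence.* By Step 4, simple modules with different numbers of strands have non-isomorphic images. So $F$ is fully faithful on the whole direct sum.

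Every simple submodule of $F(Q)$ is isomorphic to the image of a simple module. By fullness, it comes from a submodule of $Q$. Induction on length shows that the essential image of $F$ is closed under subquotients. It contains every $\mathcal P_\nu/\mathfrak m^r\mathcal P_\nu$, so it is $\mathcal M_J$. Compatibility with the monoidal actions is proved in [AP, §7.3].

### Step 6: proof of Theorem D(3)

Reversing a $\theta$-orbit of arrows only rescales the reflections in the polynomial representation by rational functions. So it does not change $H_n$ up to isomorphism, and we may take the linear orientation.

By [AP, Theorem 8.2.1], each summand of $H_n$ is then a central completion of the affine Hecke algebra of type $C_n$ with parameters $q^2$, $p_0p_1$, $p_0/p_1$. We may take $p_0=2$. We take $p_1=3$ if the framing is zero, and $p_1$ a nonzero power of $q$ if it is one.

Choose a field isomorphism $\Bbbk\cong\mathbb C$ sending $q$ to a positive transcendental number. All three parameters become positive, so the Hecke algebra has finite global dimension [OS]. Its central completions do too. ∎

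**Example.** Let $B\subset U_q(L\mathfrak{sl}_m)$ be quasi-split of type AIII with $\tau(0)=0$. Take a $\theta$-stable datum attached to a Dynkin quiver $Q$ of type $A_{m-1}$. Examples are the bipartite datum of [AP, §6.6] and the linear datum
$$V_1(c^{1/2}q^j),\qquad j=2-m,\ 4-m,\ \dots,\ m-2 .$$
By [KKOP] and Proposition 5.1, the datum is strong with zero framing for all but countably many $\sigma_0$. The Kang–Kashiwara–Kim functor has image the Hernandez–Leclerc category $\mathcal C_Q$ [Fu]. So the $B$-subquotients of objects of $\mathcal C_Q$ form a category equivalent to $\bigoplus_nH_n\text{-mod}$, with no bound on $n$ in terms of the rank.
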